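# The Q-sequence conjecture and the existence of lim Cohen–Macaulay sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Q-sequence conjecture of Hochster and Huneke for all local rings. Hochster and Strahan had reduced it to the existence of weakly lim Cohen–Macaulay sequences. We show that such sequences need not exist, in characteristic zero or in mixed characteristic. In the positive direction, we show that a complete local domain $R$ of mixed characteristic with perfect residue field has a lim Cohen–Macaulay sequence of algebras whenever $R[1/p]$ is regular.

## 1. Introduction

Local rings are Noetherian. If $M$ is finitely generated and $M/\mathbf xM$ has finite length, let $h_i(\mathbf x;M)$ be the length of the Koszul homology $H_i(\mathbf x;M)$. Put $e(\mathbf x;M)=\sum(-1)^ih_i(\mathbf x;M)\ge 0$.

Let $\mathbf x=x_1,\dots,x_d$ be a system of parameters of $(R,\mathfrak m)$. A sequence of nonzero finitely generated modules $M_n$ is

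- *lim Cohen–Macaulay* (lim CM) if $h_i(\mathbf x;M_n)=o(h_0(\mathbf x;M_n))$ for all $i\geq1$;
- *weakly lim CM* if $e(\mathbf x;M_n)/h_0(\mathbf x;M_n)\to1$.

The length $h_0$ is comparable to the number of generators, and either condition forces $\dim M_n=d$ for large $n$. So these are the usual notions. They do not depend on $\mathbf x$ [BHM, Theorem 4.6], [Ma, Proposition 2.6].

Put $I=(\mathbf x)$ and $I^{[t]}=(x_1^t,\dots,x_d^t)$. One calls $\mathbf x$ a *Q-sequence* if, for all $t$, every filtration of $R/I^{[t]}$ whose factors are quotients of $R/I$ has at least $t^d$ factors.

### Previous results

Hochster and Huneke [HH] conjectured that every system of parameters is a Q-sequence. They proved this in equal characteristic and in dimension at most two. Hochster and Strahan [HS] proved it under the following hypothesis.

$(*)$ There is a local map $R\to R'$ with $\dim R'=\dim R$ and $\dim R'/\mathfrak mR'=0$ such that $R'$ has a weakly lim CM sequence.

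They record that the conjecture is open even in dimension three.

Bhatt, Hochster and Ma [BHM] constructed lim CM sequences over F-finite rings of characteristic $p$. In mixed characteristic such sequences were known for special classes of rings [BHM], [IS].

In the negative direction, Anghel [An] found section rings of complex surfaces with no graded small Cohen–Macaulay module. Chen [Ch] and OpenAI [OAI] treated their completions. Anghel and Chindea [AC] then gave complete local domains, in characteristic zero and in mixed characteristic, with no lim CM sequence. They left open the weak form of Hochster's existence conjecture [Ho, Conjectures 10.1 and 13.1], which asks for weakly lim CM sequences.

### New results

**Theorem A.** *Every system of parameters of every local ring is a Q-sequence.*

**Theorem B.** *There are complete normal local domains $R$ with algebraically closed residue field that have no weakly lim CM sequence, and for which even $(*)$ fails. They exist*

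1. *in equal characteristic zero, in every dimension at least $3$;*
2. *in mixed characteristic $(0,p)$, for every prime $p$, in every dimension at least $4$.*

*In the four-dimensional examples of (2), $R[1/p]$ is regular away from one maximal ideal.*

**Theorem C.** *Let $R$ be a complete local domain of mixed characteristic $(0,p)$ with perfect residue field.*

1. *If $R[1/p]$ is regular, then $R$ has a lim CM sequence of module-finite $R$-algebras.*
2. *If $R[1/p]$ is locally a complete intersection, then $R$ has a weakly lim CM sequence of module-finite $R$-algebras.*

Theorem C holds in every dimension and assumes nothing about $R/pR$. By Theorem B, it can fail once $R[1/p]$ has a single bad point. We do not settle the existence question for three-dimensional rings of mixed characteristic whose generic fibre is not locally a complete intersection.

The three proofs are independent. Theorem A is a short deduction from a theorem of Cai, Lee, Ma, Schwede and Tucker (§2). Most of the work is in Theorem B (§3) and Theorem C (§§4–5).

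## 2. Proof of Theorem A

Let $R$ be a complete local domain of mixed characteristic with perfect residue field $k$. It is finite over some $A=W(k)[[y_2,\dots,y_d]]$. Let $A_\infty$ be the $p$-adic completion of $A[p^{1/p^\infty},y_2^{1/p^\infty},\dots,y_d^{1/p^\infty}]$, and let $B$ be the perfectoidization of $R\otimes_AA_\infty$. We use two facts.

- Faltings' normalized length $\lambda_\infty$ is a function with values in $[0,\infty]$ on $A_\infty$-modules killed by a power of $\mathfrak m_A$. It is additive on short exact sequences [CLMST, §2.2].
- If $J\subset R$ is generated by a system of parameters, then $\lambda_\infty(B/JB)$ equals the multiplicity $e(J)$ [CLMST, Corollary 4.0.17].

Now let $R$ be any local ring. Under a ring map, a filtration of $R/I^{[t]}$ by quotients of $R/I$ extends to a filtration of the same kind with no more factors. We may therefore pass to a complete flat local extension of the same dimension with algebraically closed residue field, and then kill a minimal prime of maximal dimension. If the resulting domain contains a field, we apply [HH]. Otherwise we are in the situation above.

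Let $I^{[t]}=J_0\subset\dots\subset J_h=R$, with $J_i=J_{i-1}+(r_i)$ and $Ir_i\subset J_{i-1}$. Multiplication by $r_i$ maps $B/IB$ onto $J_iB/J_{i-1}B$. Hence
$$t^de(I)=e(I^{[t]})=\lambda_\infty(B/I^{[t]}B)\le h\,\lambda_\infty(B/IB)=h\,e(I),$$
and so $h\ge t^d$. ∎

This is the count in [HS, Theorem 3.1], with $(B,\lambda_\infty)$ in place of a sequence of modules.

## 3. Rings with no weakly lim CM sequence

Let $Y$ be a smooth, geometrically connected projective surface over a field $K$ of characteristic zero. Let $H$ be an ample divisor with sections $x,y,z$ that have no common zero. They define a finite map $\pi:Y\to\mathbb P^2$. Put
$$S=\bigoplus_{n\ge0}H^0(Y,nH)\supset A=K[x,y,z],\qquad \mathfrak a=(x,y,z),\qquad \sigma=K_Y^2-8\chi(\mathcal O_Y).$$
Throughout this section we assume that
$$\kappa:=\frac{\sigma-H^2}{8H^2}>0 .$$

The obstruction is already visible on modules of finite length.

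**Theorem 3.1.** *There are $k\ge1$ and $\delta>0$ with the following property. For every field extension $K'/K$ and every finite-dimensional $S\otimes_KK'$-module $M$ killed by $\mathfrak a^k$,*
$$\dim M\le(1-\delta)\binom{k+2}{3}\dim M/\mathfrak aM .$$

Thus no such module is nearly free over $A/\mathfrak a^k$. The constants chosen below remain valid after extending $K$. So in the proof we assume that $K=K'$ is algebraically closed.

### 3.1. A truncated Bogomolov inequality

Let $V$ be a torsion-free sheaf of rank $n$ on $\mathbb P^2$. Its *slopes* $\mu_1(V)\ge\dots\ge\mu_n(V)$ are its Harder–Narasimhan (HN) slopes, repeated according to rank. Let $V_{\ge\theta}$ be the step of the HN filtration carrying the slopes $\ge\theta$. Define
$$\Delta(V)=\tfrac12\sum_i\mu_i(V)^2-\operatorname{ch}_2(V).$$
This is additive on direct sums and along the HN filtration. Bogomolov's inequality [HL, Theorem 3.4.1] gives $\Delta(V)\geq0$.

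On $Y$ we normalize slopes by $\mu(E)=\mu(\pi_*E)$. By Riemann–Roch this is an increasing affine function of the usual $H$-slope. Fix an integer $a\geq1$ such that $(\pi_*\mathcal O_Y)(a)$ is globally generated.

Part (1) of the next lemma is the comparison of HN polygons from [An] and [AC, §2]. We need the truncated form (3).

**Lemma 3.2.** *Let $E$ be torsion-free on $Y$, and put $V=\pi_*E$.*

1. *$\Delta(V)\ge\kappa\operatorname{rk}V$.*
2. *If $E$ is semistable, then every slope of $V$ is within $a$ of $\mu(V)$.*
3. *For every real $\theta$,*
$$\Delta(V_{\ge\theta})\ \ge\ \kappa\operatorname{rk}V_{\ge\theta+2a}-\tfrac{a^2}2\operatorname{rk}(V_{\ge\theta}/V_{\ge\theta+2a}).$$

*Proof.* (1) First let $E$ be semistable of rank $e$. Put $n=eH^2$, $\mu=\mu(V)$ and $\xi=c_1(E)/e-K_Y/2$. Riemann–Roch, Bogomolov's inequality and the Hodge index theorem on $Y$ give, for every integer $m$,
$$\chi(E(mH))\le\tfrac e2(\xi+mH)^2-\tfrac{e\sigma}8\le\tfrac n2\Big(m+\tfrac{\xi\cdot H}{H^2}\Big)^2-\tfrac{e\sigma}8 .$$
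By Riemann–Roch on $\mathbb P^2$, the left side equals
$$\tfrac n2\big(m+\mu+\tfrac32\big)^2-\tfrac n8-\big(\tfrac n2\mu^2-\operatorname{ch}_2V\big).$$
The terms linear in $m$ must agree. The constant terms then give $\frac n2\mu^2-\operatorname{ch}_2V\ge\kappa n$.

In general, push forward the HN filtration of $E$. Its factors have ranks $n_j$ and decreasing slopes $\nu_j$. Its polygon lies below the HN polygon of $V$ and has the same endpoints. Karamata's inequality gives $\sum n_j\nu_j^2\le\sum\mu_i(V)^2$. Now sum the semistable case over the factors.

(2) Let $V'$ be the first HN step of $V$. The $\mathcal O_Y$-submodule it generates is a quotient of a sum of copies of $V'(-a)$. Hence $\mu(V')-a\le\mu(V)$.

Let $V''$ be the last HN quotient. Adjunction gives a nonzero $\mathcal O_Y$-linear map $V\to\mathcal Hom(\pi_*\mathcal O_Y,V'')$, whose target embeds in a sum of copies of $V''(a)$. Hence $\mu(V)\le\mu(V'')+a$.

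(3) Put $V_0=V_{\ge\theta}$, $V_1=V_{\ge\theta+2a}$ and $U=\pi_*(E_{\ge\theta+a})$. By (2), the slopes of $U$ are $\ge\theta$ and those of $V/U$ are $<\theta+2a$. It follows that $V_1\subset U\subset V_0$ and that $V_1$ is an HN step of $U$. It also follows that the slopes of $V_0/V_1$, $U/V_1$ and $V_0/U$ lie in $[\theta,\theta+2a]$.

Write $q(-)=\frac12\sum(\mu_i(-)-\theta-a)^2$. Since rank, degree and $\operatorname{ch}_2$ are additive,
$$\begin{aligned}\Delta(V_0)-\Delta(U)&=\Delta(V_0/V_1)-\Delta(U/V_1)\\&=\Delta(V_0/U)+q(V_0/V_1)-q(U/V_1)-q(V_0/U)\\&\ge-\tfrac{a^2}2\operatorname{rk}(V_0/V_1).\end{aligned}$$
Now apply (1) to $U$. ∎

### 3.2. From modules of finite length to sheaves

The modules in Theorem 3.1 are not graded. We make them graded by pulling back along the scaling map $\mathbb A^1\times\operatorname{Spec}S\to\operatorname{Spec}S$.

**Lemma 3.3.** *There are integers $c,C_0\ge1$ with the following property. Let $k>c$, and let $M$ be a finite-dimensional $S$-module killed by $\mathfrak a^k$. Put $r=\dim M/\mathfrak aM$, and suppose that $(A/\mathfrak a^k)^{r-s}$ is a direct summand of $M$ as an $A$-module. Then there is a torsion-free sheaf $E$ on $Y$ with*
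$$\pi_*E\cong\bigoplus_{j=0}^{k-c-1}\mathcal O(-j)^{r-s}\ \oplus\ T,\qquad T=\ker(F^0\to F^1).$$
*Here $F^0$ and $F^1$ are sums of line bundles of degree at most $c$. Moreover, $F^0$ has at most $C_0r$ summands of positive degree, and at most $s$ summands $\mathcal O(-j)$ for each $0\le j<k-c$.*

*Proof.* Grade $S[u]$ by $\deg u=-1$. Define a ring map $\iota:S\to S[u]_0$ by $\iota(b)=u^nb$ for $b\in S_n$. Put $\Lambda=S\otimes_{A,\iota}A[u]$, with the first factor in degree $0$. Define
$$\alpha:\Lambda\to S[u],\qquad b\otimes g\mapsto\iota(b)g .$$
This is a map of finite graded $A[u]$-algebras. It becomes an isomorphism when $u$ is inverted, because $\iota$ extends to an automorphism of $S[u^{\pm1}]$ preserving $A[u^{\pm1}]$. So for some $c$ there is a homogeneous $\Lambda$-linear map $\beta:S[u]\to\Lambda$ with $\beta\alpha=u^c$. Enlarge $c$ so that the $A$-module $S$ has generators and relations in degrees $\le c$.

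Put
$$G=M\otimes_{S,\iota}S[u]/(u^k),\qquad G'=M\otimes_{A,\iota}A[u]/(u^k).$$
Regard $G$ as a finite graded $S$-module through the ordinary inclusion $S\subset S[u]$. The maps $\alpha$ and $\beta$ induce $A[u]$-linear maps $G'\to G\to G'$ with composite $u^c$.

Since $\iota(\mathfrak a^k)\subset(u^k)$, the module $G'$ has $(A[u]/(u^k))^{r-s}$ as a direct summand. Inside it let $P=\bigoplus_{0\le j<k-c}u^jA^{r-s}$. Multiplication by $u^c$ maps $P$ isomorphically onto an $A$-module summand of $G'$. Therefore $G\cong P\oplus Q$ as graded $A$-modules, for some $Q$.

The module $G$ is a quotient of $(S[u]/(u^k))^r$ by an $S[u]$-submodule generated in degree $0$. So it has generators and relations in degrees $\le0$ over $S$, and in degrees $\le c$ over $A$. The latter property passes to $Q$.

We now count minimal generators over $A$. The part of $G/\mathfrak aG$ in positive degrees has dimension at most $C_0r$, where $C_0$ bounds the finite dimension of $(S/\mathfrak aS)[u]_{>0}$. For $j\ge0$ we have $S[u]_{-j}=u^j\iota(S)$, so $m\mapsto m\otimes u^j$ maps $M$ onto $G_{-j}$. It sends $\mathfrak aM$ into $\mathfrak aG$, since $xm\otimes u^j=m\otimes xu^{j+1}$, and likewise for $y$ and $z$. Hence $G$ has at most $r$ minimal generators of degree $-j$. So $Q$ has at most $s$ of them when $0\le j<k-c$.

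Finally, $\mathcal Hom_{\mathbb P^2}(\widetilde G,\mathcal O)$ is a torsion-free $\pi_*\mathcal O_Y$-module, so it equals $\pi_*E$ for a torsion-free sheaf $E$. Take $F^0\to F^1$ to be the dual of a minimal presentation of $Q$. ∎

### 3.3. Proof of Theorem 3.1

We first show that, if $k$ is large enough, no $M\neq0$ as in Lemma 3.3 has $s\le r/k^3$. Suppose that $M$ does. Put $V=\pi_*E$, and put $T_D=T_{\ge-D}$ for integers $1\le D<k-c$. The constants below, including those in $O(\cdot)$, do not depend on $k$, $D$ or $M$.

*Upper bounds.* Let $F$ be the sum of the summands of $F^0$ of degree $>-(k-c)$. Then $\operatorname{rk}F\le C_0r+ks=O(r)$. The sheaf $T_D$ has no nonzero map to the other summands, so $T_D\subset F$.

Put $N=F/T_D$. It embeds in $F^0/T_D$, which is an extension of a subsheaf of $F^1$ by $T/T_D$. So $N$ is torsion-free with slopes $\le c$. As a quotient of $F$, it has slopes $>-k$. At most $ks$ of its slopes are negative, because $N/N_{\ge0}$ is a quotient of the sum of the negative summands of $F$. Using $\operatorname{ch}_2F\geq0$ and $\Delta(N)\ge0$, we get
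$$-\operatorname{ch}_2T_D\le\operatorname{ch}_2N\le\tfrac12\big(c^2\operatorname{rk}F+k^3s\big)=O(r).\tag{3.1}$$
Also $-\deg T_D=\deg N-\deg F\le c\operatorname{rk}F+k^2s=O(r)$. The slopes of $T_D$ are at most $c$, so
$$\sum_i|\mu_i(T_D)|\le 2c\operatorname{rk}F-\deg T_D\le C_1r\tag{3.2}$$
for a constant $C_1$.

*Lower bound.* The function $\Delta$ vanishes on sums of line bundles, so $\Delta(V_{\ge-D})=\Delta(T_D)$. By Lemma 3.3,
$$\operatorname{rk}V_{\ge-D+2a}\ge(D-2a)(r-s),\qquad \operatorname{rk}(V_{\ge-D}/V_{\ge-D+2a})\le2ar+\operatorname{rk}F.$$
Since $r-s\ge r/2$, Lemma 3.2(3) gives $\Delta(T_D)\ge\kappa Dr/2-O(r)$. Together with (3.1), this yields
$$\sum_i\mu_i(T_D)^2\ge\kappa Dr-C_2r\tag{3.3}$$
for a constant $C_2$.

*Summing over scales.* Choose integers $D_0\ge\max(c,2C_2/\kappa)$ and $J>4C_1/\kappa$. Put $D_j=2^jD_0$, and take $k>D_J+c$. Let $\mu$ run over the slopes of $T_{D_J}$. For $j\le J$, the slopes of $T_{D_j}$ are exactly those with $|\mu|\le D_j$. Divide (3.3) by $D=D_j$, sum over $j$, and use (3.2):
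$$\frac{J\kappa r}2\le\sum_{j=1}^{J}\ \sum_{|\mu|\le D_j}\frac{\mu^2}{D_j}\le2\sum_\mu|\mu|\le2C_1r .$$
This contradicts the choice of $J$.

Fix this $k$. Put $\bar A=A/\mathfrak a^k$, $b=\dim\bar A=\binom{k+2}3$ and $\delta=1/(b^2k^3)$. Suppose that $M$ violates the theorem. As an $A$-module, $M=(\bar A\otimes_KK^r)/Z$ with $\dim Z<\delta br$. Expand a basis of $Z$ in terms of a basis of $\bar A$. The coefficient vectors span a subspace $U\subset K^r$ with $Z\subset\bar A\otimes U$ and
$$s:=\dim U\le b\dim Z<r/k^3.$$
Then $\bar A^{r-s}$ is a direct summand of $M$, which we have just excluded. ∎

### 3.4. Proof of Theorem B

**Corollary 3.4.** *Let $R'$ be a local $S$-algebra in which $\mathfrak aR'$ is primary to the maximal ideal. Then every finitely generated $R'$-module $M$ satisfies*
$$e(x,y,z;M)\le(1-\delta)\,\ell(M/\mathfrak aM).$$

*Proof.* We may assume that $R'$ is complete. It then has a coefficient field containing $K$. We may also assume that $\dim M=3$, since otherwise the left side is $0$. By [HS, Lemma 4.3], applied to the monomial ideal $\mathfrak a^k$,
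$$\binom{k+2}3e(x,y,z;M)\le\ell(M/\mathfrak a^kM).$$
Now apply Theorem 3.1 to $M/\mathfrak a^kM$. ∎

So the condition $\sigma>H^2$ alone excludes weakly lim CM sequences over the completed cone. Even for small Cohen–Macaulay modules, the criteria of [OAI] and [AC] require in addition either $\sigma>2H^2$ or an upper bound on $K_Y\cdot H$.

For an example, let $Y$ be Hirzebruch's $(\mathbb Z/6)^5$-cover of the quintic del Pezzo surface, branched along its ten lines. It has an ample, base-point-free divisor $H$ with $H^2=1080$ and $\sigma=1872$ [An, Corollary 4.3]. The pair $(Y,H)$ is defined over a number field. The ring $S$ is a normal domain, regular away from its vertex.

For (1), take $K=\mathbb C$. Let $R$ be the completion of $S[w_1,\dots,w_j]$ at $(S_+,w_1,\dots,w_j)$, and put $\mathbf w=w_1,\dots,w_j$.

For (2), take for $K$ a finite extension of $W(\overline{\mathbb F}_p)[1/p]$ over which the data are defined. Let $O$ be its valuation ring, and let $\mathcal S$ be the integral closure of $O[x,y,z]$ in $S$. This is a finite graded $O[x,y,z]$-algebra with $\mathcal S_0=O$ and $\mathcal S[1/p]=S$. Let $R$ be the completion of $\mathcal S[w_1,\dots,w_j]$ at $(\mathfrak m_O,\mathcal S_+,w_1,\dots,w_j)$, and put $\mathbf w=p,w_1,\dots,w_j$.

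By excellence, $R$ is a normal domain in both cases. In case (2) with $j=0$, excellence also shows that $R[1/p]$ is regular away from the maximal ideal generated by $\mathcal S_+$.

Let $R\to R'$ be a local map with $\dim R'=\dim R$ and $\dim R'/\mathfrak mR'=0$. Then $x,y,z,\mathbf w$ is a system of parameters of $R'$. Let $\mathfrak p$ run over the primes containing $\mathfrak aR'$ with $\dim R'/\mathfrak p=\dim R'-3$. The sequence $\mathbf w$ is a system of parameters of $R'/\mathfrak p$, so $p\notin\mathfrak p$ in case (2). Hence Corollary 3.4 applies to each $R'_{\mathfrak p}$. For every finitely generated $R'$-module $M$, the associativity formula gives
$$\begin{aligned}e(x,y,z,\mathbf w;M)&=\sum_{\mathfrak p}e(x,y,z;M_{\mathfrak p})\,e(\mathbf w;R'/\mathfrak p)\\&\le(1-\delta)\,e(\mathbf w;M/\mathfrak aM)\\&\le(1-\delta)\,h_0(x,y,z,\mathbf w;M).\end{aligned}$$
So $R'$ has no weakly lim CM sequence. ∎

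## 4. Approximate solutions in lim CM algebras

The plan for Theorem C is as follows. We approximate a complete intersection over $A[1/p]$ by one in characteristic $p$, as in Scholze's work on weight-monodromy [Sch, §§8–9]. We then take $p$-power roots of its equations and lift them back. This gives lim CM algebras in which the original equations hold modulo a high power of $p$. In §5 we make the equations hold exactly. We carry a grading throughout in order to handle line bundles there.

Let $k$ be a perfect field of characteristic $p$, let $W=W(k)$, and let $A=W[[x]]$, where $x=x_2,\dots,x_d$. Let $O$ be the valuation ring of a completed algebraic closure of $W[1/p]$.

Grade $A[X]=A[X_1,\dots,X_N]$ by $\Gamma=\mathbb Z^\rho$, with $A$ in degree $0$ and each $X_j$ homogeneous. Let $\mathfrak b_\gamma$ be the ideal generated by the monomials in $X$ of degree $\gamma$. By Gordan's lemma, the monoid of monomials of degree $0$ has a finite minimal generating set $\mathcal M$, and each $A[X]_\gamma$ is finite over $A[X]_0$.

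Call homogeneous elements $f=f_1,\dots,f_n$ of $A[X]$ *admissible* if $n=N-\rho$ and the following hold for some integer $c\geq1$.

- **(A1)** $p^c\in\mathfrak b_\gamma+(f)+(p^{c+1})$ whenever $\pm\gamma$ is a standard basis vector.
- **(A2)** $p^c\mu^c\in p^c\mathfrak m_AA[X]+(f)$ for all $\mu\in\mathcal M$.
- **(A3)** $f$ vanishes at a point $(x,X)=(0,\xi)$ with all $\xi_j\in\mathfrak m_O$.

**Proposition 4.1.** *Let $f$ be admissible, and let $m>c$. Then there are $p$-torsion-free $\Gamma[1/p]$-graded $A[X]$-algebras $T_e$, for $e\gg0$, such that:*

1. *$f_i\in p^mT_e$ for all $i$;*
2. *$(T_e)_0$ is a local ring with residue field $k$, whose maximal ideal contains $\mathfrak m_A$ and $\mathcal M$;*
3. *the completions $B_e$ of the rings $(T_e)_0$ are finite over $A$ and form a lim CM sequence of $A$-modules.*

### 4.1. Notation and the approximation lemma

Let $\mathcal P$ be obtained from $W[[t,x]][X]$, with $\deg t=0$, by inverting all elements of degree $0$ outside $(p,t,x,X)$. Let $\mathcal P^{(l)}$ be obtained from $\mathcal P$ by adjoining $p^l$-th roots of all the variables $t,x,X$. Put
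$$F=\mathcal P/(p),\qquad P^{(l)}=\mathcal P^{(l)}/(p-t).$$
Then $P^{(l)}$ is a $p$-torsion-free graded $A[X]$-algebra, and
$$P^{(l)}/(t)=F^{1/p^l}/(t).$$
The ring $F$ is regular, and $F_0$ is local and F-finite. Every proper homogeneous ideal of $F$ lies in $\mathfrak N=(t,x,X)$.

The $p$-adic completion of $\bigcup_l\mathcal P^{(l)}$ is $W(F_{\rm perf})$, and the variables are Teichmüller elements in it. For a $t$-torsion-free perfect $F$-algebra $E$, put
$$E^\sharp=W(E)/(p-[t]).$$
This is a $p$-torsion-free $A[X]$-algebra with $E^\sharp/(p)=E/(t)$. Also $F_{\rm perf}^\sharp/(p^j)=\varinjlim_l P^{(l)}/(p^j)$ for every $j$.

The next lemma is a form of [Sch, Lemma 6.5]. The iteration in its proof is Kedlaya's; see [KL, Corollary 3.6.7].

**Lemma 4.2.** *Let $g\in A[X]$ be homogeneous, and let $a\ge m$. There is a homogeneous $h\in F_{\rm perf}$ of the same degree such that, for every $t$-torsion-free perfect $F$-algebra $E$:*

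1. *if $h\in t^{m+1}E$, then $g\in p^mE^\sharp$;*
2. *if $E$ is a valuation ring and $g=0$ in $E^\sharp$, then $h\in t^{a+1}E$.*

*Proof.* Start with $g_0=g\in W(F_{\rm perf})$. Write $g_j=[h_j]+pw_j$, and set $g_{j+1}=[h_j]+[t]w_j$. All the $g_j$ are congruent modulo $p-[t]$. Take $h=h_a$.

The addition formulas for expansions $\sum p^i[v_i]$ are homogeneous of degree one in the coordinates $v_i$. So all coordinates of all the $g_j$ are homogeneous of degree $\deg g$. In particular this holds for $h$.

Let $V$ be a perfect valuation ring over $F$ in which $t$ is a nonzero nonunit. If $h_i\in t^{i+1}V$ for all $i<j$, then $g_j\in[t]^jW(V)$ by induction. Suppose that $j$ is the first index with $h_j\notin t^{j+1}V$. Then $t^{j+1}/h_j$ is a nonunit of $V$, so $g_{j+1}$ is $[h_j]$ times a unit. The iteration preserves this form. Hence $h_i$ is a unit multiple of $h_j$ for all $i\geq j$. Also $g$ divides $p^{j+1}\ne0$ in $V^\sharp$, so $g\neq 0$ there.

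This proves (2), which is trivial when $t$ is a unit. It also shows that $h\in t^{m+1}V$ implies $g_{m+1}\in[t]^{m+1}W(V)$.

For (1), let $v\in E$ be a coordinate of $g_{m+1}$. By the last observation and the valuative criterion, $v/t^{m+1}$ is integral over $E$. So there is $b$ with $t^b(v/t^{m+1})^q\in E$ for all powers $q$ of $p$. Taking $q$-th roots with $q\ge b$ gives $v\in t^mE$. Thus $g_{m+1}\in[t]^mW(E)$. ∎

### 4.2. Proof of Proposition 4.1

**Step 1: equations in characteristic $p$.** Choose compatible $p$-power roots of $p$ and of the $\xi_j$. They define a map from $F$ to the tilt $O^\flat$, with $t\mapsto p^\flat$, $x\mapsto0$ and $X\mapsto\xi^\flat$. The induced map $A[X]\to(O^\flat)^\sharp=O$ is evaluation at $(0,\xi)$.

By (A1), there is in every degree a monomial that does not vanish at $\xi$. Choose one, $\nu_i$, of degree $\deg f_i$. Choose $b$ such that every $\nu_i$ divides $t^b$ in $O^\flat$. Apply Lemma 4.2 to $f_i$ with $a=m+b+1$, obtaining $h_i$. By part (2) of that lemma,
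$$h_i=t^{m+1}\zeta_i\nu_i\ \text{ in }O^\flat\quad\text{for some }\zeta_i\in tO^\flat.\tag{4.1}$$

Choose a power $q_0$ of $p$ such that $H_i:=h_i^{q_0}$ lies in $F$ for all $i$. Put
$$D=F/\big((H):t^\infty\big).$$

**Step 2: $D$ is nonzero and has the expected dimension.** Let $F'$ be defined like $F$, with $n$ further polynomial variables $z_i$ of degree $0$. Put $H_i'=(h_i-t^{m+1}z_i\nu_i)^{q_0}$.

Let $\mathfrak q$ be a minimal prime of $(H')$ with $t\notin\mathfrak q$. It is homogeneous. Put $D'=F'/\mathfrak q$ and $E=D'_{\rm perf}$. Lemma 4.2(1) gives $f_i\in p^{c+1}E^\sharp$. Since $E^\sharp$ is $p$-torsion-free, this has two consequences.

- By (A2), $\mu^c\in(t,x)E$ for all $\mu\in\mathcal M$. So $(t,x,z)$ is primary to the maximal ideal of $D'_0$, and $\dim D'_0\le d+n$.
- By (A1), $D'_\gamma\neq0$ whenever $\pm\gamma$ is a basis vector. Otherwise $p$ would be a unit in $E^\sharp$, whereas $E/(t)\ne0$. So $D'_\gamma\neq0$ for all $\gamma$, and $D'\otimes_{D'_0}\operatorname{Frac}D'_0$ is a Laurent polynomial ring in $\rho$ variables.

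Let $\mathfrak N'=(t,x,z,X)$, which has height $d+n+N$. The dimension inequality [Mat, Theorem 15.5] and Krull's height theorem give
$$d+n+\rho\ \ge\ \dim D'_0+\rho\ \ge\ \operatorname{ht}(\mathfrak N'/\mathfrak q)\ =\ d+n+N-\operatorname{ht}\mathfrak q\ \ge\ d+n+\rho .$$
So $\operatorname{ht}\mathfrak q=n$, and $t,x,z$ is a system of parameters of $D'_0$.

Such a $\mathfrak q$ exists, because by (4.1) the map $F'\to O^\flat$ with $z\mapsto\zeta$ kills $H'$ but not $t$. It follows that $t$ is not nilpotent in $D'/(z)$. This ring is a quotient of $F/(H)$, so $D\ne0$.

The same argument without the variables $z$ applies to each minimal prime of $(H)\subset F$ that avoids $t$. It shows the following.

- $t,x$ is a system of parameters of $D_0$.
- Each $D_\gamma$ is a finite $D_0$-module of dimension $d$.
- $(H)$ has height $n$ in the regular ring $F[1/t]$.

By the last point, some power $t^{b'}$ kills both the Koszul homology $H_1(H;F)$ and the $t$-power torsion of $F/(H)$.

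**Step 3: lifting.** By Lemma 4.2(1), $f_i\in p^mD_{\rm perf}^\sharp$. So, in $F_{\rm perf}^\sharp$, each $f_i$ lies in the ideal generated by $p^m$ and the elements $[v]$ with $v\in\ker(F_{\rm perf}\to D_{\rm perf})$.

Let $\mathfrak h$ be the ideal generated by all the $[H_i^{1/p^e}]$. For $v$ as above, $(tv)^{1/p^m}$ lies in the radical ideal of $F_{\rm perf}$ generated by all the $H_i^{1/p^e}$. Hence
$$p[v]=[tv]\in(\mathfrak h+(p))^{p^m}\subset\mathfrak h+(p^{m+1}).$$
So for every large $q=p^e$ we have $pf_i\in([H_1^{1/q}],\dots,[H_n^{1/q}],p^{m+1})$.

Let $G_i$ be the $p^m$-th power of a homogeneous element of $P^{(e+m)}$ that agrees with $H_i^{1/qp^m}$ modulo $t$. Then $G_i\equiv[H_i^{1/q}]$ modulo $p^{m+1}$. Hence $pf_i\in(G,p^{m+1})$ holds already in $P^{(l)}$, for some $l\ge e+m$. Define
$$T_e=P^{(l)}/\big((G):p^\infty\big).$$
This ring is $p$-torsion-free and satisfies (1).

**Step 4: comparison modulo $\varpi=t^{1/p}$.** Put $\bar F=F^{1/p^l}$ and $\bar H=H^{1/q}$. Since $\bar F$ is free over $F^{1/q}$,
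$$\bar D:=\bar F/\big((\bar H):t^\infty\big)=D^{1/q}\otimes_{F^{1/q}}\bar F .$$
Take $e$ so large that $\epsilon=b'/q<1/p$. Then $t^\epsilon$ kills $H_1(\bar H;\bar F)$ and the $t$-power torsion of $\bar F/(\bar H)$. We claim that
$$T_e/(\varpi)\cong\bar D/(\varpi)\quad\text{as graded rings.}\tag{4.2}$$

First we show that $\varpi$ kills the $t$-power torsion of $P^{(l)}/(G)$. Suppose that $t^\alpha v=\sum u_iG_i$ with $\alpha\ge1/p$. Choose $\bar u_i\in\bar F$ agreeing with $u_i$ modulo $t$. Then $\sum\bar u_i\bar H_i=\varpi v'$ for some $v'\in\bar F$, and therefore $t^\epsilon v'=\sum u_i'\bar H_i$ for some $u_i'$. So $\bar u-t^{1/p-\epsilon}u'$ is a syzygy of $\bar H$, and $t^\epsilon$ times it is a Koszul syzygy.

It follows that $t^\epsilon u$ is congruent modulo $\varpi$ to a Koszul syzygy of $G$. Hence $t^{\alpha+\epsilon}v\in\varpi\cdot(G)$. We can thus lower $\alpha$ by $1/p-\epsilon$, and repeat until $\alpha<1/p$.

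Now let $v\in(G):t^\infty$, and let $\bar v\in\bar F$ agree with $v$ modulo $t$. Since $\varpi v\in(G)$, we have $\varpi\bar v\in(\bar H,t)$. So $\bar v$ is congruent modulo $t^{1-1/p}$, and hence modulo $\varpi$, to an element of $(\bar H):t^\infty$. The same argument works with the two sides exchanged. The two saturated ideals therefore agree modulo $\varpi$, which proves (4.2).

**Step 5: the lim CM property.** The ring $P^{(l)}_0$ is finite over the local ring $P^{(0)}_0$, and modulo $p$ it is a quotient of $F_0^{1/p^l}$. So it is local with residue field $k$. Its quotient $(T_e)_0$ is nonzero by (4.2). This proves (2).

A basis of $\bar D$ over $D^{1/q}$ is given by the monomials $\nu$ in $t,x,X$ with exponents in $p^{-l}\mathbb Z\cap[0,1/q)$. The vectors $q\deg\nu$ lie in a bounded set independent of $e$ and $l$. Hence $\bar D_0$ is a nonempty direct sum of modules $(D_\gamma)^{1/q}$, with $\gamma$ in a fixed finite subset of $\Gamma$.

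Over an F-finite local ring, the Frobenius pushforwards of a finite module of full dimension form a lim CM sequence [BHM, Theorem 5.4]. Apply this to the finitely many $D_\gamma$, with the parameters $t,x_2^p,\dots,x_d^p$, and take $p$-th roots. We get
$$h_i(\varpi,x;\bar D_0)=o\big(h_0(\varpi,x;\bar D_0)\big)\qquad(i\ge1,\ e\to\infty).$$
The element $\varpi$ is a nonzerodivisor on $\bar D_0$ and on $B_e$. So (4.2) gives $h_i(\varpi,x;B_e)=h_i(\varpi,x;\bar D_0)$ for all $i$.

Finally, $B_e/(p)$ has a filtration by $p$ copies of $B_e/(\varpi)$. Hence
$$h_i(p,x;B_e)\le p\,h_i(\varpi,x;B_e),\qquad h_0(p,x;B_e)\ge h_0(\varpi,x;B_e).$$
In particular the complete local ring $B_e$ is finite over $A$, and (3) follows. ∎

## 5. Proof of Theorem C

Let $R$ be as in Theorem C, with residue field $k$, and assume that $R[1/p]$ is locally a complete intersection. Choose $A=W[[x_2,\dots,x_d]]\subset R$ over which $R$ is finite. Write $R=A[X_1,\dots,X_a]/I$, with each $X_j$ mapping into $\mathfrak m$.

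### 5.1. Reduction to admissible equations

**Lemma 5.1.** *There is a graded polynomial ring $A[X_1,\dots,X_N]$, with $X_1,\dots,X_a$ of degree $0$, and an admissible sequence $f$ in it, such that for all large $c$:*

- *$p^cI\subset(f)$;*
- *$p^c\in\mathfrak b_{\deg f_i}+(f)$ for all $i$.*

*Proof.* Put $A'=A[1/p]$ and $Z=\operatorname{Spec}R[1/p]$. Suppose that a morphism factors as a regular embedding with ideal $\mathcal I$ followed by a smooth morphism. Its virtual cotangent class is $\tau=[\Omega]-[\mathcal I/\mathcal I^2]\in K_0$, where $\Omega$ comes from the smooth factor. This class is independent of the factorization and additive under composition [SGA6, VIII.2].

*A finite cover.* The conormal module $\mathcal E=(I/I^2)[1/p]$ is a vector bundle of rank $a$ on $Z$. On its full flag bundle $\mathrm{Fl}\to Z$, the classes $[\mathcal E]$ and $[\Omega_{\mathrm{Fl}/Z}]$ are sums of line bundles.

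Since $Z$ is affine, [GLL, Theorem 5.1] applies. For any closed subscheme of $\mathrm{Fl}$, it gives a section of a power of a relatively very ample line bundle whose zero set contains no positive-dimensional component of any fibre of that subscheme. Apply this $\dim(\mathrm{Fl}/Z)$ times.

The resulting sections form a regular sequence on each fibre. So their zero scheme $\operatorname{Spec}C_0$ is finite and faithfully flat over $Z$. It is regularly embedded in $\mathrm{Fl}$, and its conormal bundle is a sum of line bundles. Therefore $\tau(C_0/A')$ has rank $0$ and is an integer combination of line bundles $L_1,\dots,L_\rho$.

*A graded complete intersection.* Put $C=\bigoplus_{\gamma\in\mathbb Z^\rho}L_1^{\gamma_1}\otimes\dots\otimes L_\rho^{\gamma_\rho}$. Graded $C$-modules are equivalent to $C_0$-modules, and the $L_i$ correspond to graded free modules. The ring $C$ is smooth over $C_0$, with $\Omega_{C/C_0}\cong C^\rho$.

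Extend $X_1,\dots,X_a$ first to a presentation of $C_0$ and then to a graded presentation $C=A'[X]/J$. The conormal sequences show that $J/J^2$ is graded projective, with class
$$\sum_j[C\,dX_j]-[C^\rho]-\tau(C_0/A').$$
So $J/J^2\oplus F_1\cong F_2$ for some graded free modules $F_1,F_2$. Adjoin variables that map to $0$ and have the degrees of a basis of $F_1$. Then $J/J^2$ becomes graded free, with a basis $f_1,\dots,f_n$, where $n=N-\rho$.

By Nakayama's lemma, some $u\in1+J$ kills $J/(f)$, and we may replace $u$ by its component of degree $0$. Adjoin one more variable $X'$ of degree $0$ and the equation $uX'-1$. After renaming, we have
$$C=A'[X_1,\dots,X_N]/(f_1,\dots,f_n),\qquad n=N-\rho .$$

*Rescaling.* The map $\operatorname{Spec}C\to\operatorname{Spec}A'$ is surjective. Choose a point over $x=0$ with coordinates algebraic over $W[1/p]$. Multiply the generators $X_j$ with $j>a$ by a high power of $p$, and clear denominators in $f$.

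Every $\mu\in\mathcal M$ then satisfies in $C$ a monic equation with lower coefficients in $\mathfrak m_A$. For $X_1,\dots,X_a$ this holds already in $R$. For the other generators it holds because $C_0$ is finite over $A'$. Likewise, all coordinates of the chosen point lie in $\mathfrak m_O$. This gives (A2) and (A3).

Finally, $IC=0$, and $\mathfrak b_\gamma C=C$ for all $\gamma$. Clearing denominators gives (A1) and the two remaining assertions. ∎

### 5.2. Regular generic fibre

The next lemma is Elkik's approximation argument [El], written for power series.

**Lemma 5.2.** *Let $R=Q/J$ with $Q=W[[y_1,\dots,y_r]]$, and suppose that $R[1/p]$ is regular. There is $c'$ with the following property. Let $B$ be a $p$-torsion-free complete local ring, and let $\phi:Q\to B$ be a local map with $\phi(J)\subset p^mB$, where $m>2c'$. Then $\phi$ is congruent modulo $p$ to a local $W$-algebra map that kills $J$.*

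*Proof.* Let $\mathfrak p$ be a maximal ideal of $Q[1/p]$ containing $J$. Its residue field $L$ is finite over $W[1/p]$. The gradient map $\mathfrak p/\mathfrak p^2\to L^r$ is onto, as one sees from the minimal polynomials of the $y_i$. By dimension it is bijective. Also $J_{\mathfrak p}$ is generated by part of a regular system of parameters. Hence the gradient $\partial:J/J^2\to R^r$ becomes split injective when $p$ is inverted. Choose $\omega:R^r\to J/J^2$ with $\omega\partial=p^{c'}$.

The map $\psi=p^{-m}\phi:J/J^2\to B/p^mB$ is $R$-linear. Let $v_i\in B$ lift the value of $\psi\omega$ on the $i$-th basis vector. Define $\phi'(y_i)=\phi(y_i)-p^{m-c'}v_i$. For $g\in J$, Taylor's formula gives
$$\phi'(g)\equiv\phi(g)-p^{m-c'}\psi(\omega\partial g)\equiv0\pmod{p^{2m-2c'}} .$$
Since $2m-2c'>m$, we may iterate and pass to the limit. ∎

*Proof of Theorem C(1).* Write $R=Q/IQ$ with $Q=A[[X_1,\dots,X_a]]$. Apply Proposition 4.1 to the sequence $f$ of Lemma 5.1, with $m>c+2c'$. Since $p^cI\subset(f)$ and $T_e$ is $p$-torsion-free, the natural map $Q\to B_e$ sends $I$ into $p^{m-c}B_e$.

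By Lemma 5.2, this map is congruent modulo $p$ to one that factors through $R$. The change does not affect the Koszul homology of $p,x$ on $B_e$. So the $B_e$ are module-finite $R$-algebras and form a lim CM sequence. ∎

### 5.3. Complete intersection generic fibre

*Proof of Theorem C(2).* Take $f$ and $c$ from Lemma 5.1, and put $\gamma_i=\deg f_i$. Let $\mu_{ij}$ be finitely many monomials of degree $\gamma_i$ that generate $\mathfrak b_{\gamma_i}$. Introduce variables $s=(s_{ij})$ of degree $0$, and put
$$g_i=f_i-p^{c+1}\sum_js_{ij}\mu_{ij}\in A[[s]][X].$$
We have $g\equiv f$ modulo $p^{c+1}$, and $g=f$ at $s=0$. So $g$ is admissible over $A[[s]]$, with the same $c$. Apply Proposition 4.1 to $g$ with $m=2c+2$, and write $T=T_e$.

Then $f_i\in p^{c+1}T$, so $p^c\in\mathfrak b_{\gamma_i}T+p^{c+1}T$. Taking components of degree $0$ and using that $T_0$ is local, we get $p^c\in\mathfrak b_{\gamma_i}T$. Hence $g_i\in p^{c+2}\mathfrak b_{\gamma_i}T$. By homogeneity, $g_i=p^{c+2}\sum_jv_{ij}\mu_{ij}$ with $v_{ij}\in T_0$. Setting $s'_{ij}=s_{ij}+pv_{ij}$, we obtain the exact equations
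$$f_i=p^{c+1}\sum_js'_{ij}\mu_{ij}.$$
Therefore $p^cI\subset p^{c+1}(s')T$, and so $I$ maps into $(s')T_0$. Thus $B_e'=B_e/(s')$ is a module-finite $R$-algebra.

The ideals $(p,x,s')$ and $(p,x,s)$ of $B_e$ are equal, so
$$h_0(p,x;B_e')=h_0(p,x,s;B_e).$$
Repeated use of the identity $e(y,\mathbf z;M)=e(\mathbf z;M/yM)-e(\mathbf z;0:_My)$ gives
$$e(p,x;B'_e)\ge e(p,x,s';B_e)=e(p,x,s;B_e).$$
The $B_e$ form a lim CM sequence over $A[[s]]$, and $e\le h_0$ always holds. Hence $e(p,x;B_e')/h_0(p,x;B_e')\to1$. ∎
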